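\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\cinf}{C^\infty}
\newcommand{\norm}[1]{\Vert #1 \Vert}

\begin{document}
\title[Isospectral Potentials]{Compactness of Isospectral Potentials in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smooth potentials $V$ for which $\Delta+V$ has a prescribed spectrum are known to form a compact set on closed manifolds of dimension at most three. We prove compactness in every dimension for flat tori with arbitrary lattice, for compact Lie groups with bi-invariant metrics, and for the projective spaces. On a general closed manifold we reduce the question to a bound in a H\"older space of any order greater than $-2$.
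\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro.sec}

How far the spectrum of a Schr\"odinger operator determines its potential depends strongly on the underlying manifold. In negative curvature, with simple length spectrum, the potential is determined completely, by results of Guillemin--Kazhdan \cite{GKz} and Croke--Sharafutdinov \cite{CS}. On the circle, McKean--Trubowitz \cite{MT} showed that isospectral potentials fill out a torus, usually of infinite dimension. Sums of one-variable potentials produce equally large families on rectangular tori of any dimension.

What one can hope for in general is compactness. Br\"uning \cite{Br} proved this for closed manifolds of dimension $n\le 3$, and the case $n\ge4$ has remained open. Donnelly \cite{Do} obtained compactness under an a priori bound in $H^\sigma$ with $\sigma>\frac n2-2$, and for non-negative potentials when $n\le 9$. For a flat torus $\bbR^n/\Lambda$, the work of Eskin--Ralston--Trubowitz \cite{ERT} (see also Gordon--Kappeler \cite{GK}) reduces the problem to Hill's equation, provided that vectors of $\Lambda$ with equal length agree up to sign. This condition excludes $\bbZ^n$ and every other lattice with a non-trivial symmetry. The corresponding compactness results for metrics, due to Osgood--Phillips--Sarnak \cite{OPS} and recently Li--Wu--Zhou \cite{LWZ}, also stop at dimension three.

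The obstacle is scaling. The first two heat invariants bound the $L^2$ norm, but for $n\ge4$ this does not prevent a potential from concentrating like $\epsilon^{-2}V(x/\epsilon)$. In this paper we exclude concentration, in all dimensions, on the classical model spaces listed below. The strategy is taken from the treatment of isoresonant surfaces by Borthwick--Perry \cite{BP}, which builds on \cite{OPS}. There the estimate that the heat invariants cannot supply comes from the Selberg zeta function. All closed geodesics contribute to it with the same sign, so that knowledge of the total controls each contribution. The heat invariants then finish the argument by interpolation. We will find a sum over closed geodesics that plays the same role for potentials.

Let $M$ be a closed connected Riemannian manifold of dimension $n$, with positive Laplacian $\Delta$. All potentials are real and smooth. We set
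$$
\Iso(V_0):=\bigl\{V\in\cinf(M):\ \Delta+V\text{ and }\Delta+V_0\text{ have the same spectrum}\bigr\},
$$
where eigenvalues are counted with multiplicity.

\begin{theorem}\label{group.thm}
Let $M$ be a compact connected Lie group with a bi-invariant metric, for example any flat torus. Then $\Iso(V_0)$ is compact in the $\cinf$ topology for every $V_0$.
\end{theorem}

There is no restriction on the dimension, the lattice, or the size or sign of $V_0$. To our knowledge the result is new even for $\bbR^4/\bbZ^4$.

In rank one a different invariant is available, and leads to the same conclusion:

\begin{theorem}\label{proj.thm}
Let $M$ be one of $\mathbb{RP}^l$, $\mathbb{CP}^l$, $\mathbb{HP}^l$ with $l\ge2$, or the Cayley plane, with its standard metric. Then $\Iso(V_0)$ is compact in the $\cinf$ topology for every $V_0$.
\end{theorem}

Both theorems rest on a criterion valid for any $M$. For $s>0$ define the H\"older norm of order $-s$ by
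\begin{equation}\label{holder.def}
\norm{V}_{(-s)}:=\sup_{0<t\le1}t^{s/2}\norm{e^{-t\Delta}V}_\infty .
\end{equation}

\begin{theorem}\label{crit.thm}
Let $M$ be any closed Riemannian manifold and $0<s<2$. A subset of $\Iso(V_0)$ is precompact in the $\cinf$ topology if and only if it is bounded with respect to $\norm{\cdot}_{(-s)}$.
\end{theorem}

Since $H^\sigma$ controls \eqref{holder.def} with $s=\frac n2-\sigma$, this contains Donnelly's Sobolev criterion and Br\"uning's theorem. The excluded value $s=2$ is the one left invariant by the scaling above. We do not know how to verify the criterion on an arbitrary manifold. In particular, the case of the spheres $S^n$, $n\ge4$, is not settled here.

In \S\ref{wave.sec}--\ref{heat.sec} we collect the three kinds of spectral invariants that will be used. Theorem~\ref{crit.thm} is proved in \S\ref{crit.sec}, and Theorems~\ref{group.thm} and \ref{proj.thm} are deduced from it in \S\ref{cpt.sec}. The main difficulty for groups is that many families of closed geodesics may share a single length. The positivity argument that overcomes this is postponed to \S\ref{dir.sec}.

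\section{Wave invariants}\label{wave.sec}

Let $G$ be a compact connected Lie group with a bi-invariant metric and Haar measure of mass one. Let $\frt$ be the Lie algebra of a maximal torus, of dimension $r$, identified with its dual by the metric. We write
$$
\Lambda:=\ker(\exp|_{\frt}),\qquad \Lambda^*:=\{\nu\in\frt:\ \nu\cdot\Lambda\subset2\pi\bbZ\}.
$$
Suppose there are $N$ positive roots, with half-sum $\rho$, and set
$$
\varpi(\xi):=\prod_{\alpha>0}\alpha\cdot\xi .
$$
The roots lie in $\Lambda^*$, so $2\rho\in\Lambda^*$. For a torus we have $N=0$, $\rho=0$ and $\varpi=1$.

The irreducible representations are indexed by dominant weights $\mu\in\Lambda^*$. The representation $\mu$ has character $\chi_\mu$ and dimension $D_\mu=\varpi(\mu+\rho)/\varpi(\rho)$. Its matrix coefficients span a space of dimension $D_\mu^2$, on which $\Delta$ acts by $|\mu+\rho|^2-|\rho|^2\ge|\mu|^2$. If $V_\mu$ denotes the component of $V$ in this space, then
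\begin{equation}\label{sup.mu}
\norm{V_\mu}_\infty\le D_\mu\norm{V_\mu}_2 .
\end{equation}

The geodesics of $G$ are the curves $g\exp(tX)h$. By Schur's lemma, the correlation of $V$ along them is
$$
\Gamma(X):=\iint V(gh)\,V(g\exp(X)h)\>dg\>dh=\sum_\mu\norm{V_\mu}_2^2\,\frac{\chi_\mu(\exp X)}{D_\mu}.
$$
For $X\in\frt$ we thus have $\Gamma(X)=\sum_{\nu\in\Lambda^*}\gamma(\nu)e^{i\nu\cdot X}$, where
\begin{equation}\label{gamma.def}
\gamma(\nu):=\sum_\mu\norm{V_\mu}_2^2\,\frac{\mult_\mu(\nu)}{D_\mu}\ \ge0
\end{equation}
and $\mult_\mu(\nu)$ is the weight multiplicity. These coefficients decrease rapidly and sum to $\norm{V}_2^2$. Each $d\in\Lambda$ gives a family of closed geodesics of length $|d|$, and the mean square of the average of $V$ over these geodesics is
\begin{equation}\label{w.def}
w(d):=\int_0^1\Gamma(sd)\>ds=\sum_{\nu\cdot d=0}\gamma(\nu).
\end{equation}

For tori, the following invariants are among those of \cite{ERT}.

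\begin{proposition}\label{wave.prop}
Assume that $r\ge2$ and that $V$ has mean zero. For each $\ell>0$, the spectrum of $\Delta+V$ determines
\begin{equation}\label{wave.inv}
\sum_{d\in\Lambda,\ |d|=\ell}e^{i\rho\cdot d}\,\varpi(d)^2\,w(d).
\end{equation}
\end{proposition}

\begin{proof}
Choose a smooth real function $f$ with $f(x)=\sqrt x$ for $x\ge1$. Set $P:=\Delta+|\rho|^2$ and $A:=f(P)$. The distribution
$$
\Theta_V(t):=\tr e^{-itf(P+V)}
$$
is a spectral invariant. We write $\Psi^j$ for the classical pseudodifferential operators of order $j$, and refer to \cite{Ta} for the functional calculus and Egorov's theorem. Expanding the resolvent of $P+V$ to second order gives
$$
f(P+V)=A+Q_V\mod\Psi^{-3}.
$$
Here $Q_V:=\partial_\epsilon f(P+\epsilon V)|_{\epsilon=0}\in\Psi^{-1}$ is linear in $V$, is equivariant under isometries, and has principal symbol $V/(2|\xi|)$.

Put $Q_V(s):=e^{isA}Q_Ve^{-isA}$. By Egorov's theorem and Duhamel's formula, $B(t):=e^{itA}e^{-itf(P+V)}$ is a smooth family in $\Psi^0$ satisfying
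$$
B(t)=I-i\int_0^tQ_V(s)\>ds-\int_0^t\!\!\int_0^sQ_V(s)Q_V(s')\>ds'\>ds\mod\Psi^{-3}.
$$
Because $A$ commutes with $G\times G$, we may average $B(t)$ over this group without changing $\Theta_V(t)=\tr e^{-itA}B(t)$. The linear term averages to zero, since $V$ does. The average of $B(t)$ is therefore $I+B'(t)$, where $B'(t)\in\Psi^{-2}$ is bi-invariant, with principal symbol at the identity
\begin{equation}\label{symbol}
b_{-2}(t,\xi)=-\frac1{8|\xi|^2}\int_0^t\!\!\int_0^t\Gamma\Bigl((s-s')\frac{\xi}{|\xi|}\Bigr)\>ds\>ds'.
\end{equation}

The operator $B'(t)$ is convolution with a central distribution $k_t$. Up to a smoothing operator we may take $k_t$ to be supported near the identity. There Haar measure is a constant multiple of $j(X)^2dX$, with $j$ smooth, $\Ad$-invariant and $j(0)=1$. Kirillov's character formula \cite{Ki} reads
$$
j(X)\frac{\chi_\mu(\exp X)}{D_\mu}=\int_Ge^{i\Ad_g(\mu+\rho)\cdot X}\>dg .
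$$
Hence the eigenvalue of $B'(t)$ on the representation $\mu$ is $b(t,\mu+\rho)$, where $b(t,\cdot)$ is the Euclidean Fourier transform of $j\cdot(k_t\circ\exp)$, suitably normalized. This is an $\Ad$-invariant classical symbol with principal part \eqref{symbol}.

Every $\xi\in\Lambda^*+\rho$ with $\varpi(\xi)\ne0$ is conjugate under the Weyl group to exactly one $\mu+\rho$. So, modulo smooth functions of $t$,
$$
\Theta_V(t)-\Theta_0(t)=c\sum_{\xi\in\Lambda^*+\rho}\varpi(\xi)^2\,b(t,\xi)\,e^{-it|\xi|}
$$
with $c>0$, and we may cut $b$ off near $\xi=0$.

Let $\ell$ be the length of a vector of $\Lambda$. Choose $\beta\in\cinf_0(0,\infty)$ with $\beta(\ell)=1$ and with no other such length in its support. Pair the last formula with $\beta(t)e^{i\lambda t}$, apply Poisson summation, and substitute $\xi=\lambda\eta$. Up to $O(\lambda^{-\infty})$ the result is a constant times
$$
\lambda^{r+2N}\sum_{d\in\Lambda}e^{i\rho\cdot d}\iint\beta(t)\,\varpi(\eta)^2\,b(t,\lambda\eta)\,e^{i\lambda(t-t|\eta|-\eta\cdot d)}\>d\eta\>dt .
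$$
The phase is stationary only at $t=|d|$, $\eta=-d/|d|$, and the terms with $|d|\ne\ell$ sum to $O(\lambda^{-\infty})$. For $|d|=\ell$ the critical point is non-degenerate, with critical value $\ell$, and the determinant and signature of the Hessian do not depend on $d$. Since $s\mapsto\Gamma(sd)$ is even and has period one, $b_{-2}(\ell,-d/\ell)=-\ell^2w(d)/8$. By stationary phase, the coefficient of the leading term $e^{i\lambda\ell}\lambda^{2N-2+(r-1)/2}$ is the sum \eqref{wave.inv}, multiplied by a non-zero constant independent of $V$.
\end{proof}

\section{Band invariants}\label{band.sec}

Now let $M$ be one of the projective spaces of Theorem~\ref{proj.thm}, scaled to have diameter $\pi/2$. Its geodesics are closed, of length $\pi$. For a unit tangent vector $v$, let $\bar V(v)$ be the average of $V$ over the geodesic through $v$.

Let $\lambda_k$ be the distinct eigenvalues of $\Delta$, with multiplicities $N_k$. The gaps between them tend to infinity. For large $k$, therefore, $\Delta+V$ has a cluster of exactly $N_k$ eigenvalues $\lambda_k+\tau_{k,j}$ with $|\tau_{k,j}|\le\norm{V}_\infty$.

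\begin{theorem}[Weinstein \cite{We}, Guillemin \cite{Gu}]\label{band.thm}
For every continuous function $f$,
$$
\lim_{k\to\infty}\frac1{N_k}\sum_{j=1}^{N_k}f(\tau_{k,j})=\int_{SM}f(\bar V(v))\>dv,
$$
where $dv$ is Liouville measure of mass one.
\end{theorem}

The support of the limiting distribution is the range of $\bar V$. In particular, $\sup|\bar V|$ is constant on $\Iso(V_0)$.

\section{Heat invariants}\label{heat.sec}

On any closed manifold there is an expansion
$$
\tr e^{-t(\Delta+V)}\sim(4\pi t)^{-n/2}\sum_{k=0}^\infty a_k(V)\,t^k .
$$
If $R$ is the scalar curvature, then
\begin{equation}\label{a12}
a_1(V)=a_1(0)-\int_MV,\qquad a_2(V)=a_2(0)+\int_M\bigl(\tfrac12V^2-\tfrac16RV\bigr).
\end{equation}
On a group $R$ is constant, so the mean of $V$ and $\norm{V}_2$ are both constant on $\Iso(V_0)$.

The structure of the higher coefficients is well known \cite{Br,Do,Gi}. We record it in the form that we need.

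\begin{proposition}\label{heat.prop}
Let $m\ge1$. There is a constant $c_m\ne0$ such that
$$
a_{m+2}(V)-a_{m+2}(0)-c_m\norm{\nabla^mV}_2^2
$$
is a finite sum of integrals
\begin{equation}\label{monomial}
\int_M\bigl\langle T,\ \nabla^{j_1}V\otimes\dots\otimes\nabla^{j_p}V\bigr\rangle,\qquad p\ge1.
\end{equation}
Here the smooth tensors $T$ depend only on the metric, and each $j_i\le m$. The total order $J:=j_1+\dots+j_p$ satisfies $J=0$ if $p=1$, $J<2m$ if $p=2$, and $J\le2m+4-2p$ if $p\ge3$.
\end{proposition}

\begin{proof}
The invariant $a_{m+2}$ is the integral of a universal sum of complete contractions of covariant derivatives of $V$ and of the curvature tensor \cite{Gi}. Each term has weight $2m+4$, where a $j$-th derivative of either has weight $j+2$. A term with $p$ factors of $V$ thus has $J\le2m+4-2p$, with equality only if it contains no curvature.

For $p=1$, integration by parts removes all derivatives from $V$. For $p\ge2$ we have $J\le2m$, so integration by parts reduces every $j_i$ to at most $m$ without increasing $J$. A contraction with $p=2$ and $J=2m$ becomes $\pm\norm{\nabla^mV}_2^2$ after we integrate by parts and commute derivatives, at the cost of terms with smaller $J$.

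The total coefficient $c_m$ is universal and can be computed on a flat torus. There Duhamel's formula shows that the quadratic part of the heat trace is asymptotic to
$$
(4\pi t)^{-n/2}\,\frac{t^2}2\int_0^1\bigl\langle e^{-u(1-u)t\Delta}V,V\bigr\rangle\>du .
$$
Hence $c_m=\frac{(-1)^m}{2\,m!}\int_0^1u^m(1-u)^m\,du\ne0$.
\end{proof}

\section{A compactness criterion}\label{crit.sec}

Earlier arguments estimate the terms \eqref{monomial} by the Sobolev inequality, which is where the dimension enters. We use instead an interpolation inequality whose exponents do not involve $n$. It is a non-endpoint form of the refined Sobolev inequalities of G\'erard--Meyer--Oru \cite{GMO}.

\begin{lemma}\label{interp.lemma}
Let $s>0$, $m\ge1$ and $0\le j\le m$. Suppose that $\frac{j+s}{m+s}<\theta\le1$, or that $j=m$ and $\theta=1$. Then
$$
\norm{\nabla^jV}_{2/\theta}\le C\,\norm{V}_{H^m}^{\theta}\,\norm{V}_{(-s)}^{1-\theta}.
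$$
\end{lemma}

\begin{proof}
The case $\theta=1$ is trivial. Otherwise set $V_t:=(t\Delta)^me^{-t\Delta}V$. By the spectral theorem,
$$
V=V_*+\frac1{(m-1)!}\int_0^1V_t\>\frac{dt}t,\qquad V_*:=\sum_{i<m}\frac{\Delta^i}{i!}e^{-\Delta}V.
$$
For $t\le1$, the Gaussian bounds on the derivatives of the heat kernel give
$$
\norm{\nabla^jV_t}_\infty\le Ct^{-j/2}\norm{e^{-t\Delta/2}V}_\infty\le Ct^{-(j+s)/2}\norm{V}_{(-s)}.
$$
The spectral theorem and elliptic regularity give
$$
\norm{\nabla^jV_t}_2\le Ct^{(m-j)/2}\norm{V}_{H^m}.
$$
The term $V_*$ obeys the same two estimates with $t=1$. By H\"older's inequality,
$$
\norm{\nabla^jV_t}_{2/\theta}\le Ct^{[\theta(m+s)-(j+s)]/2}\,\norm{V}_{H^m}^\theta\,\norm{V}_{(-s)}^{1-\theta}.
$$
The power of $t$ is positive, so this can be integrated against $dt/t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit.thm}]
One direction is clear from $\norm{V}_{(-s)}\le\norm{V}_\infty$. For the other, suppose that $V$ ranges over a subset of $\Iso(V_0)$ on which $\norm{V}_{(-s)}$ is bounded, and fix $m\ge1$.

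Every term \eqref{monomial} satisfies
$$
\sum_{i=1}^p\frac{j_i+s}{m+s}=\frac{J+ps}{m+s}<2 .
$$
This is immediate for $p\le2$. For $p\ge3$ it follows from
$$
J+ps\le2(m+s)-(p-2)(2-s),
$$
and here we use $s<2$. We can therefore choose exponents $\theta_i$, admissible in Lemma~\ref{interp.lemma} for the orders $j_i$, with $\sum\theta_i<2$. Since $M$ has finite volume, H\"older's inequality with exponents $2/\theta_i$ bounds the term by $C\norm{V}_{H^m}^{\sum\theta_i}$. The lemma with $j=0$ likewise bounds $\norm{V}_2^2$ by a power of $\norm{V}_{H^m}$ less than two.

Because $a_{m+2}(V)$ is fixed, Proposition~\ref{heat.prop} now gives, for some $\epsilon>0$,
$$
\norm{V}_{H^m}^2\le C\bigl(\norm{\nabla^mV}_2^2+\norm{V}_2^2\bigr)\le C\bigl(1+\norm{V}_{H^m}^{2-\epsilon}\bigr).
$$
Thus the set is bounded in every $H^m$, and so precompact in $\cinf(M)$.
\end{proof}

Eigenvalues depend continuously on $V$ in the supremum norm, so $\Iso(V_0)$ is closed. To prove that it is compact, it therefore suffices to establish the bound
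\begin{equation}\label{goal}
\norm{e^{-t\Delta}V}_\infty\le Ct^{-3/4},\qquad 0<t\le1,\quad V\in\Iso(V_0).
\end{equation}

\section{Compactness theorems}\label{cpt.sec}

\subsection{Compact Lie groups}

After subtracting a constant, we may assume by \eqref{a12} that all potentials in $\Iso(V_0)$ have mean zero. They also share the same $L^2$ norm.

Let $\calD$ be the set of primitive vectors of $\Lambda^*$, with $\delta$ and $-\delta$ identified. The mass of $\gamma$ in the direction $\delta\in\calD$ is
$$
\gamma_\delta:=\sum_{l\in\bbZ\setminus\{0\}}\gamma(l\delta)\ \le\ \norm{V}_2^2 .
$$
On a torus this is the squared $L^2$ norm of the part of $V$ that depends only on $\delta\cdot x$. The essential estimate says that complicated directions carry uniformly little mass.

\begin{proposition}\label{dir.prop}
For every $p>0$ there is a constant $C_p$ such that
$$
\gamma_\delta\le C_p|\delta|^{-p}
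$$
for all $\delta\in\calD$ and all $V\in\Iso(V_0)$.
\end{proposition}

The proof is given in \S\ref{dir.sec}. Note that the proposition says nothing about the distribution of mass along a fixed direction. That information will come from the heat invariants, through Theorem~\ref{crit.thm}.

\begin{proof}[Proof of Theorem~\ref{group.thm}]
By \eqref{sup.mu},
\begin{equation}\label{mu.sum}
\norm{e^{-t\Delta}V}_\infty\le\sum_{\mu\ne0}e^{-t|\mu|^2}D_\mu\norm{V_\mu}_2 .
\end{equation}
We divide the dominant weights $\mu\ne0$ into three classes.

Suppose first that some root $\alpha$ is neither parallel nor orthogonal to $\mu$. Choose its sign so that $\alpha\cdot\mu>0$. Then $\mu$ and $\mu-\alpha$ are linearly independent weights of the representation $\mu$. Write $\mu=l\delta$ and $\mu-\alpha=l'\delta'$ with $\delta,\delta'$ primitive and $l,l'>0$. Since $|\delta\wedge\delta'|$ is bounded below,
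$$
c\,ll'\le|\mu\wedge(\mu-\alpha)|=|\mu\wedge\alpha|\le C|\mu| .
$$
This means that $|\delta||\delta'|\ge c|\mu-\alpha|$. For large $\mu$, one of the two primitive vectors thus has length at least $c|\mu|^{1/2}$. By \eqref{gamma.def} we have $\norm{V_\mu}_2^2\le D_\mu\min(\gamma_\delta,\gamma_{\delta'})$. As $D_\mu$ grows polynomially, Proposition~\ref{dir.prop} shows that $\norm{V_\mu}_2=O(|\mu|^{-\infty})$, uniformly in $V$. The contribution of this class to \eqref{mu.sum} is bounded.

Next suppose that $\mu$ is orthogonal to all roots. Then $D_\mu=1$ and $\norm{V_\mu}_2^2\le\gamma(\mu)$. By Cauchy--Schwarz on each line and Proposition~\ref{dir.prop}, this class contributes at most
$$
\sum_{\delta\in\calD}\gamma_\delta^{1/2}\Bigl(\sum_{l\ne0}e^{-2tl^2|\delta|^2}\Bigr)^{1/2}\le Ct^{-1/4}.
$$

In the remaining case $\mu$ is parallel to one positive root and orthogonal to all the others. Such weights lie on finitely many lines, and $D_\mu\le C|\mu|$ by the dimension formula. Their contribution is at most
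$$
C\norm{V}_2\Bigl(\sum_{l\ge1}l^2e^{-ctl^2}\Bigr)^{1/2}\le Ct^{-3/4}.
$$
This proves \eqref{goal}, and Theorem~\ref{crit.thm} applies.
\end{proof}

If $G$ is simple of rank at least two, only the first class occurs. In that case the invariants \eqref{wave.inv} and the $L^2$ norm already bound every Sobolev norm of $V$.

\subsection{Projective spaces}

Here we must pass from a bound on $\bar V$ to a bound on $V$. To avoid the conjugate points of $M$, we invert the geodesic average on real projective planes. We use the following standard facts \cite{Be}. In polar coordinates about $x\in M$, the volume density is $\sin^{n-1}\!y\,\cos^q\!y$ for $0<y<\pi/2$, with $q=0,1,3$ or $7$. The isotropy group $K$ of $x$ is transitive on unit vectors at $x$. Finally, $x$ lies on a totally geodesic $\Sigma\cong\mathbb{RP}^2$ of curvature one.

\begin{proof}[Proof of Theorem~\ref{proj.thm}]
The heat kernel of $M$ is a function $H(t,y)$ of the distance $y$. Regard
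$$
\psi_t:=H(t,y)\sin^{n-2}\!y\,\cos^q\!y
$$
as a function on $\Sigma$, with $y$ the distance to $x$. The area density of $\Sigma$ is $\sin y$, so comparison of polar coordinates gives
\begin{equation}\label{slice}
e^{-t\Delta}V(x)=c\int_K\int_\Sigma(V\circ k)\,\psi_t\>dA\>dk .
\end{equation}
The function $\psi_t$ is Lipschitz. The Gaussian bounds for $H$ and its gradient imply
$$
|\psi_t|+t^{1/2}|\nabla\psi_t|\le Ct^{-1}e^{-y^2/Ct},
$$
and hence $\norm{\psi_t}_{W^{1,4/3}(\Sigma)}\le Ct^{-3/4}$.

For a function $u$ on $\Sigma$, let $Fu(z)$ be the mean of the averages of $u$ over the geodesics through $z$. The kernel of $F$ is a constant divided by the sine of the distance. On $\mathbb{RP}^2$ this is smooth away from the diagonal, and $F$ is a self-adjoint elliptic element of $\Psi^{-1}$. Its eigenvalue on spherical harmonics of degree $2l$ is $P_{2l}(0)^2>0$, where $P_{2l}$ is the Legendre polynomial. Thus $F^{-1}\in\Psi^1$ exists, and it is bounded from $W^{1,4/3}$ to $L^{4/3}$ \cite{Ta}.

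Geodesics of $k\Sigma$ are geodesics of $M$, so $|F(V\circ k)|\le\sup|\bar V|$. Consequently,
$$
\Bigl|\int_\Sigma(V\circ k)\,\psi_t\>dA\Bigr|=\Bigl|\int_\Sigma F(V\circ k)\;F^{-1}\psi_t\>dA\Bigr|\le Ct^{-3/4}\sup|\bar V| .
$$
By Theorem~\ref{band.thm} the supremum is constant on $\Iso(V_0)$. Now \eqref{slice} gives \eqref{goal}, and Theorem~\ref{crit.thm} completes the proof.
\end{proof}

\section{Directional estimates}\label{dir.sec}

It remains to prove Proposition~\ref{dir.prop}. If $r=1$ there is only one direction, so we assume $r\ge2$. The sums \eqref{wave.inv} mix infinitely many directions, and may have terms of both signs. We will apply Poisson summation a second time, to convert them into sums of non-negative terms. A counting argument then shows that every long $\delta$ appears in one of these sums from which all short directions are absent. Unless otherwise indicated, constants in this section depend only on $G$ and its metric.

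For $\delta\in\calD$, write $\nu^\perp$ for the orthogonal projection of $\nu\in\frt$ to $\delta^\perp$. The lattice $\Lambda\cap\delta^\perp$ has rank $r-1$ and covolume $c_0|\delta|$. Its dual $L_\delta$ is the projection of $\Lambda^*$, and has covolume a constant multiple of $|\delta|^{-1}$. If $\nu\in\Lambda^*$ is not parallel to $\delta$, then
\begin{equation}\label{separation}
|\nu^\perp|=\frac{|\nu\wedge\delta|}{|\delta|}\ge\frac c{|\delta|}.
\end{equation}
Let $K_\delta$ be the projection of $\Lambda^*+\rho$, which is a coset of $L_\delta$. By \eqref{separation},
\begin{equation}\label{count}
\#\{\kappa\in K_\delta:\ |\kappa|^2\le u\}\le C_u|\delta|^{r-1}.
\end{equation}

\begin{lemma}\label{atom.lemma}
For every $u\ge0$, the quantity
\begin{equation}\label{Z.def}
Z(u):=\sum_{\delta\in\calD}\frac{\gamma_\delta}{|\delta|}\sum_{\kappa\in K_\delta,\ |\kappa|^2=u}\varpi(\kappa)^2
\end{equation}
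is constant on $\Iso(V_0)$.
\end{lemma}

\begin{proof}
We have $w(0)=\norm{V}_2^2$ and $0\le w(d)\le w(0)$. By Proposition~\ref{wave.prop}, for any even Schwartz function $\phi$ on $\bbR$, the sum
$$
S(\phi):=\sum_{d\in\Lambda}e^{i\rho\cdot d}\varpi(d)^2w(d)\phi(|d|)
$$
is constant on $\Iso(V_0)$. According to \eqref{w.def},
$$
w(d)=\gamma(0)+\sum_{\delta\in\calD,\ \delta\cdot d=0}\gamma_\delta .
$$
Let $\Phi_q$ be the Fourier transform of $\phi(|x|)$ on $\bbR^q$. It is radial, so it makes sense on any Euclidean space of dimension $q$. We apply Poisson summation on $\Lambda$ and on each $\Lambda\cap\delta^\perp$, recalling that $-\rho\equiv\rho$ modulo $\Lambda^*$. This gives
\begin{equation}\label{S.split}
S(\phi)=c_1\gamma(0)\sum_{\xi\in\Lambda^*+\rho}\varpi(i\partial)^2\Phi_r(\xi)
+\sum_{\delta\in\calD}\frac{\gamma_\delta}{c_0|\delta|}\sum_{\kappa\in K_\delta}\varpi_\delta(i\partial)^2\Phi_{r-1}(\kappa),
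\end{equation}
where $c_1>0$ and $\varpi_\delta$ is the restriction of $\varpi$ to $\delta^\perp$.

Fix $\psi\in\cinf_0(-1,1)$ with $\psi^{(2N)}(0)=1$. For $0<\eta\le1$ set
$$
\psi_\eta(v):=\eta^{2N}\psi\Bigl(\frac{v-u}\eta\Bigr).
$$
If $h$ is a homogeneous polynomial of degree $2N$, then
$$
h(i\partial)\bigl[\psi_\eta(|\kappa|^2)\bigr]=(-4)^Nh(\kappa)\,\psi_\eta^{(2N)}(|\kappa|^2)+\sum_{j<2N}h_j(\kappa)\,\psi_\eta^{(j)}(|\kappa|^2),
$$
with polynomials $h_j$ that depend linearly on $h$. This function is supported in $|\kappa|^2\le u+1$. It is bounded uniformly in $\eta$ and for $h$ in a bounded set. As $\eta\to0$, it tends to $(-4)^Nh(\kappa)$ where $|\kappa|^2=u$, and to zero elsewhere.

We first isolate $\gamma(0)$. Take $u=|\rho|^2$, and choose $\phi$ so that $\Phi_r(\xi)=\psi_\eta(|\xi|^2)$. The first term of \eqref{S.split} then converges to
$$
(-4)^Nc_1\gamma(0)\sum_{\xi\in\Lambda^*+\rho,\ |\xi|=|\rho|}\varpi(\xi)^2 ,
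$$
and the sum is positive because it includes $\xi=\rho$. On the other hand,
$$
\Phi_{r-1}(\kappa)=\frac1{2\pi}\int_\bbR\psi_\eta(|\kappa|^2+x^2)\>dx .
$$
The integrand is supported on a set of $x$ of measure $O(\eta^{1/2})$. So the derivatives of $\Phi_{r-1}$ of order $2N$ are $O(\eta^{1/2})$, and they are supported in a fixed ball. For each individual $V$ the masses $\gamma_\delta$ decrease rapidly. By \eqref{count}, the second term of \eqref{S.split} therefore tends to zero. Hence $\gamma(0)$ is constant on $\Iso(V_0)$.

It follows that the second term of \eqref{S.split} is constant on $\Iso(V_0)$ for every $\phi$. Now let $u\ge0$ be arbitrary, and choose $\phi$ so that $\Phi_{r-1}(\kappa)=\psi_\eta(|\kappa|^2)$. By \eqref{count} and dominated convergence, this term tends to $(-4)^Nc_0^{-1}Z(u)$ as $\eta\to0$.
\end{proof}

Every term of \eqref{Z.def} is non-negative, so each is bounded by the value of $Z(u)$ for $V_0$. The next lemma provides many values of $u$ from which to choose.

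\begin{lemma}\label{many.lemma}
There are constants $u_0,c>0$ with the following property. For every sufficiently long $\delta\in\calD$, the function $|\kappa|^2$ takes at least $c|\delta|^{1/(r-1)}$ distinct values on the set
$$
\bigl\{\kappa\in K_\delta:\ |\kappa|^2\le u_0,\ \ \varpi(\kappa)^2\ge c|\delta|^{-2N}\bigr\}.
$$
\end{lemma}

\begin{proof}
A long primitive vector is not parallel to any root. By \eqref{separation}, $|\alpha^\perp|\ge c/|\delta|$ for all roots $\alpha$. Put $e_\alpha:=\alpha^\perp/|\alpha^\perp|$. Finitely many sufficiently thin slabs cannot cover the unit sphere of $\delta^\perp$. Hence there is a unit vector $e\in\delta^\perp$ with $|e\cdot e_\alpha|\ge c_2$ for all $\alpha$, where $c_2>0$ depends only on $r$ and $N$.

Every point of $\frt$ lies within a fixed distance $C_2$ of $\Lambda^*+\rho$. By projection, the same is true of $\delta^\perp$ and $K_\delta$. Choose $\kappa_0\in K_\delta$ within distance $C_2$ of $c_2^{-1}(C_2+2)e$. If $\kappa\in\delta^\perp$ and $|\kappa-\kappa_0|\le1$, then $|\kappa|^2$ is at most a constant $u_0$, and $|e_\alpha\cdot\kappa|\ge1$ for all $\alpha$. Therefore
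$$
|\varpi(\kappa)|=\prod_{\alpha>0}|\alpha^\perp|\,|e_\alpha\cdot\kappa|\ge c|\delta|^{-N}.
$$

By Minkowski's theorem, $L_\delta$ contains a vector $v\ne0$ with $|v|\le C|\delta|^{-1/(r-1)}$. The points $\kappa_0+jv$, for integers $0\le j\le|v|^{-1}$, belong to the set in question. Their squared norm is a quadratic polynomial in $j$, which takes no value more than twice.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dir.prop}]
Since $\gamma_\delta\le\norm{V_0}_2^2$, we need only consider long vectors $\delta$. For $S\ge1$ let
$$
E_S:=\bigl\{|\kappa|^2:\ \kappa\in K_{\delta'},\ |\kappa|^2\le u_0,\ \delta'\in\calD,\ |\delta'|\le S\bigr\}.
$$
There are $O(S^r)$ such directions $\delta'$, so \eqref{count} gives $\#E_S\le CS^{2r-1}$. Take
$$
S:=c_3|\delta|^{1/((r-1)(2r-1))},
$$
with $c_3$ so small that $\#E_S$ is less than the number of values provided by Lemma~\ref{many.lemma}. Then there exists $\kappa\in K_\delta$ such that
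$$
u:=|\kappa|^2\le u_0,\qquad u\notin E_S,\qquad\varpi(\kappa)^2\ge c|\delta|^{-2N}.
$$

We evaluate $Z(u)$ in two ways, as Lemma~\ref{atom.lemma} allows. For $V\in\Iso(V_0)$, we discard all terms of \eqref{Z.def} but one, and obtain
$$
Z(u)\ge c\,\gamma_\delta\,|\delta|^{-2N-1}.
$$
For $V_0$, whose directional masses we denote by $\gamma^0_{\delta'}$, the condition $u\notin E_S$ means that no direction of length at most $S$ contributes. By \eqref{count},
$$
Z(u)\le C\sum_{|\delta'|>S}|\delta'|^{r-2}\gamma^0_{\delta'} .
$$
The right side does not involve $V$, and it is $O(S^{-\infty})$ because $V_0$ is smooth. Since $S$ is a positive power of $|\delta|$, comparison of the two estimates gives $\gamma_\delta=O(|\delta|^{-\infty})$, uniformly on $\Iso(V_0)$.
\end{proof}

\end{document}
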